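\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\bw}{\boldsymbol{\omega}}
\newcommand{\be}{\boldsymbol{\eta}}
\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\bv}{\boldsymbol{\upsilon}}
\newcommand{\BCint}{{}^{\mathrm{BC}}\!\!\int}
\newcommand{\defi}[1]{\textbf{#1}}

\title[Common zeros of $p$-adic integrals]{Uniform bounds for common zeros of $p$-adic integrals on curves of arbitrary reduction}
\author{Claude}
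\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a curve of genus $g$ over a finite extension $K$ of $\Q_p$. We prove that three independent abelian integrals on $X$, based at a $K$-point, have at most $N(g,K)$ common zeros in $X(\C_p)$, whatever the reduction type of $X$. Two integrals suffice if the Jacobian has potentially good reduction. This extends the uniform Chabauty bounds of Stoll and of Katz, Rabinoff, and Zureick-Brown from $K$-points to all geometric points. The main step is a uniform bound on the degree of a point at which three integrals take $K$-rational values.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Coleman \cite{ColChab,ColTor} used $p$-adic integration to study both rational points and torsion points on curves. In each case, the points of interest lie in a set of the following kind. Let $X$ be a curve of genus $g\geq 2$ over a finite extension $K$ of $\Q_p$, with Jacobian $J$, and let $V$ be a $K$-subspace of $H^0(X,\Omega^1)$. A \defi{$V$-packet} is a set
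\[\Big\{x\in X(\C_p)\ \Big|\ \int_{x_0}^x\omega=0\text{ for all }\omega\in V\Big\},\qquad x_0\in X(\C_p),\]
where $\int$ is the abelian integral. If $V$ contains every holomorphic $1$-form, this is a torsion packet. If $V$ is the annihilator of a Mordell--Weil group, it is the Chabauty--Coleman locus. A single integral can have infinitely many zeros in one residue disc, so the usual Newton polygon argument does not bound a packet. The earlier results closest to ours are the following.

\begin{itemize}
\item Raynaud \cite{Ray} proved that torsion packets are finite. For good reduction curves over unramified fields and $p>2g$, Coleman \cite{ColRam} showed that Galois-stable torsion packets are unramified, and Buium \cite{Bui} bounded their size. Dogra--Pandit \cite{DP} extended this method to groups of small finite rank.
\item Stoll \cite{Sto}, for hyperelliptic curves, and Katz--Rabinoff--Zureick-Brown \cite{KRZB}, in general, bounded the number of \emph{$K$-points} of a $V$-packet independently of the reduction type when $\dim V\geq3$.
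\item The paper \cite{KRZB} also bounds whole torsion packets, provided that every component of the stable reduction, of genus $\gamma$ and with $\nu$ nodes, satisfies $g>2\gamma+\nu$.
\item Using heights, Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuh} bounded the intersection of $X$ with any subgroup of $J$ of finite rank. Yu--Yuan--Zhou \cite{YYZ} gave explicit bounds. These results do not bound a general $V$-packet, because the subgroup of $J(\C_p)$ annihilated by a proper subspace $V$ has uncountable rank.
\end{itemize}

The purpose of this paper is to bound entire Galois-stable packets, with no condition on the reduction. We call the pair $(X,V)$ \defi{admissible} if $\dim V\geq 3$, or if $\dim V\geq 2$ and $J$ has potentially good reduction. Write $G_K$ for the absolute Galois group of $K$.

\begin{thm}\label{t:count}
There is a constant $N(g,K)$ such that, for every admissible pair $(X,V)$ of genus $g$ over $K$, every $G_K$-stable $V$-packet in $X(\C_p)$ has at most $N(g,K)$ points.
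\end{thm}

The packet of a $K$-point is always $G_K$-stable. We deduce Theorem~\ref{t:count} from a bound on degrees.

\begin{thm}\label{t:degree}
There is a constant $D(g,K)$ with the following property. Let $(X,V)$ be an admissible pair of genus $g$ over $K$, and let $x\in X(\overline K)$ satisfy $\int_x^{\sigma x}\omega=0$ for all $\sigma\in G_K$ and $\omega\in V$. Then $[K(x):K]\leq D(g,K)$.
\end{thm}

Thus, once the degree of $x$ exceeds $D(g,K)$, the logarithms of the classes $[\sigma x-x]$ span a subspace of codimension at most $2$ in $\operatorname{Lie}(J)\otimes\C_p$.

The proof is by compactness. As in the algorithm of Katz--Kaya \cite{KK}, we compare abelian and Berkovich--Coleman integrals, embed a basic wide open in a good reduction curve, and write each $1$-form as an exact form plus a combination of fixed forms. A sequence of counterexamples then has a limit, which is a generic point of a fixed curve. If the counterexamples stay near unramified points, their Frobenius conjugates solve a system of analytic equations that is nondegenerate at the limit, and this is impossible. Otherwise, we show that many of their conjugates cluster together.

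The main difficulty comes from bad reduction. After rescaling on a component, the forms in $V$ may be arbitrarily close to exact, and then the clusters are invisible in the limit. In this case we show that an analytic curve would have to contain the image of a map that behaves like a nowhere differentiable function.

Several ingredients are classical. Comparing Galois orbits with Newton polygons goes back to \cite{ColRam}. Applying a characteristic polynomial of Frobenius to points is standard in work on torsion points, as is the use of ultrapowers; see \cite{Sca}. Lemma~\ref{l:growth} is a uniform version of the relation between growth and Frobenius slopes studied by Dwork \cite{Dwo} and N.~Katz \cite{Kat}.

Our results have two limitations.
\begin{itemize}
\item The constants are not explicit, and they depend on $K$.
\item We do not treat $\dim V=2$ when $J$ has positive potential toric rank.
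\end{itemize}

The paper is organized as follows. Section 2 collects background. Section 3 moves a sequence of counterexamples to a fixed good reduction curve. Section 4 studies the growth of primitives. Sections 5 and 6 rule out the counterexamples, which proves Theorem~\ref{t:degree}. In section 7, we deduce Theorem~\ref{t:count} and apply it over number fields.

\section{Preliminaries}

Let $p$ be any prime. Let $v$ be the valuation on $\C_p$ with $v(p)=1$, and put $|\cdot|=p^{-v(\cdot)}$. We write $\pi$ for a uniformizer of $K$ and $\F_q$ for its residue field. Vectors carry the maximum norm.

\subsection{Semistable Models}

Call a semistable model over $\cO_K$ of a genus $g$ curve \defi{adapted} if the components of its special fiber are smooth, the components and nodes are defined over $\F_q$, and there are at most $4g$ of each. This property is preserved by finite extension of $K$.

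A curve acquires split stable reduction over an extension of degree bounded in terms of $g$. After a further quadratic extension, one can subdivide the loops of its dual graph. Since $K$ has finitely many extensions of each degree, there is a single finite extension of $K$ over which every genus $g$ curve over $K$ has an adapted model.

Fix an adapted model, with skeleton $\Gamma$. The formal fiber of a smooth point is a disc $v(z)>0$. The formal fiber of a node is an annulus $0<v(z)<m$ over $K$, with $m\geq v(\pi)$. The \defi{depth} of a point is $v(z)$ in a disc and $\min(v(z),m-v(z))$ in an annulus. The formal fiber of a component is a simply connected basic wide open.

\subsection{Integral Comparison}

For a path $\gamma$ from $x$ to $y$ and a holomorphic form $\omega$, one has
\[\BCint_\gamma\omega-\int_x^y\omega=\sum_i c_i(\gamma)\,\BCint_{\gamma_i}\omega.\]
Here the loops $\gamma_i$ give a basis of $H_1(\Gamma)$, and $c_i(\gamma)$ is the integral of the $i$th dual tropical $1$-form along the image of $\gamma$ in $\Gamma$; see \cite[Section 3.3]{KK} and \cite[Section 3]{KRZB}. We use three consequences.
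\begin{enumerate}
\item Inside the formal fiber of a component, the two integrals agree between points with the same image in $\Gamma$. In particular, they agree between conjugate points.
\item On the annulus of a node, they differ by $c(\omega)\big(v(z(y))-v(z(x))\big)$, where $c$ is linear in $\omega$.
\item If $J$ has potentially good reduction, then $\Gamma$ is a tree and $c=0$. In this case the residue theorem also shows that $\omega$ has residue zero along every such annulus.
\end{enumerate}

\subsection{Zeros on Discs and Annuli}

On one of our discs or annuli, write a nonzero holomorphic form as $\omega=\sum a_iz^i\,dz/z$. At every radius,
\begin{equation}\label{e:slopes}
\text{the terms of largest absolute value have }|i|\leq 2g.
\end{equation}
On a disc this holds because $\omega$ has $2g-2$ zeros. On an annulus it is the slope bound of \cite[Section 4]{KRZB}. The next lemma is also from \cite{KRZB}.

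\begin{lem}\label{l:zeros}
Suppose $a_0=0$, and let $F$ be an analytic primitive of $\omega$. The number of zeros of $F$ of depth at least $\epsilon>0$ is bounded in terms of $p$, $g$, and $\epsilon$.
\end{lem}

\begin{proof}
At such a depth, \eqref{e:slopes} shows that the valuation of $a_iz^i$ exceeds the minimal one by at least $(|i|-2g)\epsilon$. Division by $i$ lowers it by at most $\log_p|i|$. So the exponents of the largest terms of $F$ are bounded.
\end{proof}

\subsection{Limits}

Fix a nonprincipal ultrafilter on the positive integers. Let $C$ be the ring of bounded sequences in $\C_p$, modulo those tending to zero along the ultrafilter. It is a complete algebraically closed valued field. We write $\lim$ for the class of a sequence. Because $K$ is locally compact, a bounded sequence in $K$ has its limit in $K$. A sequence of $\C_p$-points of a $K$-affinoid has a limit $C$-point, and analytic functions commute with this operation.

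\begin{lem}\label{l:jacobian}
Let $f_1,\dots,f_b$ be analytic functions on a $K$-affinoid with \'etale coordinates $t_1,\dots,t_b$. Suppose that all the $f_i$ take values in $K$ at a $C$-point at which $t_1$ is transcendental over $K$. Then $\det(\partial f_i/\partial t_j)$ vanishes at that point.
\end{lem}

\begin{proof}
The fiber through the point is a $K$-affinoid. The locus in it where the determinant is nonzero is \'etale over $K$, so it consists of finitely many algebraic points.
\end{proof}

\section{Passage to a Good Reduction Curve}

Until the end of section 6, we assume that Theorem~\ref{t:degree} is false. We pass to subsequences and replace $K$ by finite extensions as needed. We then have admissible pairs $(X_n,V_n)$ with adapted models, and points $x_n$ satisfying the hypothesis of the theorem, with $[K(x_n):K]\to\infty$.

\subsection{Locating the Points}

Let $Z_n$ be the disc or annulus containing $x_n$. By admissibility, we may replace $V_n$ by a $2$-dimensional subspace of forms with residue zero on $Z_n$. We may assume that one of the following holds.
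\begin{enumerate}
\item[(A)] $Z_n$ is a disc, and the degree of the reduction of $x_n$ tends to infinity.
\item[(B)] $Z_n$ is defined over $K$, and the depth of $x_n$, in a coordinate over $K$, tends to zero.
\end{enumerate}
Indeed, if $Z_n$ is defined over $K$, then all conjugates of $x_n$ are zeros of one analytic primitive of a nonzero form in $V_n$. Lemma~\ref{l:zeros} forces the depth to tend to zero.

Let $\overline Y$ be the component containing the reduction of $x_n$. If $Z_n$ is an annulus, take the component at the nearer end. There are finitely many possibilities for $\overline Y$ together with its nodes, so we may take these to be independent of $n$. In case (B), let $\bar a\in\overline Y(\F_q)$ be the reduction of $x_n$, also independent of $n$. In case (A), let $\bar a$ be any rational point that is not a node.

\subsection{A Fixed Basic Wide Open}

Choose a rational function $\bar t$ on $\overline Y$, of degree greater than $2g$, with a simple zero at $\bar a$. Let $S$ consist of $\bar a$, the nodes, the poles of $\bar t$, and the zeros of $d\bar t$. We may assume that these points are rational.

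Glue a disc to each end of the formal fiber of $\overline Y$ in $X_n$. This embeds the formal fiber in a curve $Y_n$ over $K$ with good reduction $\overline Y$; see \cite[Section 3]{ColRec} and \cite[Section 2]{CM}. Let $Y$ be one fixed curve with this reduction. By Riemann--Roch, $\bar t$ lifts to maps $t$ and $t_n$ from the smooth models of $Y$ and $Y_n$ to $\mathbb P^1$.

Let $U\subset Y$ be the affinoid lying over $\overline Y\setminus S$. For each point of $S$, choose a coordinate $z$ on its residue disc. For small rational $r>0$, let $W$ be the union of $U$ and the annuli $0<v(z)<r$.

\begin{lem}
For some $r$ independent of $n$, there are open immersions $j_n\colon W\to X_n$ over $K$ with $t_n\circ j_n=t$. They are congruent to the identity modulo $\pi^{2/3}$.
\end{lem}

\begin{proof}
The smooth models of $Y$ and $Y_n$ agree modulo $\pi$. Consider the locus of pairs in $Y\times_{\mathbb P^1}Y_n$ that agree modulo $\pi^{2/3}$. Over $U$, it is the graph of an isomorphism, since $\bar t$ is \'etale there.

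At a point of $S$, the functions $t$ and $t_n$, or their inverses, are integral power series in $z$ that agree modulo $\pi$. For small $v(z)$, their derivatives have valuation $\mu v(z)$, where $\mu$ depends only on $\bar t$. If $3(\mu+1)r<v(\pi)$, Newton's lemma, applied in both directions, shows that our locus is also the graph of an isomorphism over $W$. Its image lies in the part of $Y_n$ coming from $X_n$.
\end{proof}

For large $n$, the point $x_n$ lies in $j_n(W)$, and we regard it as a point of $W$. Let $a\in Y(K)$ be the zero of $t$ over $\bar a$, and let $D_a$ be its residue disc. In case (A), we have $x_n\in U$. In case (B), we have $x_n\in D_a$ and $v(t(x_n))\to0$.

Choose a basis $\bw_n=(\omega_n^1,\omega_n^2)$ of $j_n^*V_n$ that is integral on $U$ and has linearly independent reductions. By \eqref{e:slopes}, these forms are bounded on $W$ uniformly in $n$. After decreasing $r$, Montel's theorem lets us assume that $\bw_n$ converges to a pair $\bw=(\omega^1,\omega^2)$ of forms on $W$ over $K$. The function
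\[\rho=\omega^2/\omega^1\]
has nonconstant reduction. The forms $\bw_n$ have residue zero on $D_a\cap W$, and their Coleman integrals on $W$ satisfy
\begin{equation}\label{e:vanish}
\int_{x_n}^{\sigma x_n}\bw_n=0\qquad(\sigma\in G_K).
\end{equation}
From now until section 7, all integrals are Coleman integrals on $W$.

\subsection{Decomposition of $1$-forms}

Let $\phi$ be the $K$-linear lift of the $q$-power Frobenius on $U'=U\cup D_a$ with $t\circ\phi=t^q$. It is overconvergent, and it induces an automorphism $\Phi$ of $H^1_{\mathrm{dR}}(W)$. This space is an extension of a space of residues by $H^1_{\mathrm{dR}}(Y)$ \cite[Section 4]{ColRec}. On the residues, $\Phi$ acts by $q$. On $H^1_{\mathrm{dR}}(Y)$, it acts semisimply, with Weil numbers of weight one as eigenvalues. So we may assume that $\Phi$ is diagonalizable over $K$, with eigenvalues $\alpha_i$ satisfying $|q|\leq|\alpha_i|\leq1$. We also assume $U(K)\neq\emptyset$.

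Represent an eigenbasis by forms $\eta_i$, so that
\[\phi^*\eta_i=\alpha_i\eta_i+dg_i.\]
When $|\alpha_i|=1$, we take $\eta_i$ and $g_i$ to be regular on $U'$. After decreasing $r$ and rescaling, the $\eta_i$ are bounded on $W$ and $|g_i|\leq1$ on $W$. Let $E_0$ be the span of the $\eta_i$ with $|\alpha_i|=1$, and let $E_+$ be the span of the others. We let $\Phi$ act on these spaces by $\Phi\eta_i=\alpha_i\eta_i$, and put $\|\sum c_i\eta_i\|=\max|c_i|$. Write
\begin{equation}\label{e:decomp}
\bw_n=d\mathbf h_n+\bv_n+\be_n,\qquad \bv_n\in E_0^2,\quad \be_n\in E_+^2.
\end{equation}
By the open mapping theorem, we can arrange that $\mathbf h_n$, $\bv_n$, and $\be_n$ converge. After decreasing $r$ once more, $\mathbf h_n$ converges uniformly and boundedly on $W$.

\section{Growth of Primitives}

A \defi{class} is a residue disc of $U$ or the annulus $D_a\cap W$, over any complete algebraically closed extension of $K$. For points $y,z$ of one class, set
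\[d(y,z)=v(t(y)-t(z)),\qquad D(y,\delta)=\{z\mid d(y,z)\geq\delta\}.\]
Then
\begin{equation}\label{e:distance}
\min\big(d(\phi y,\phi z),1\big)=\min\big(q\,d(y,z),1\big).
\end{equation}
If $q\delta<1$, then $\phi$ maps $D(y,\delta)$ onto $D(\phi y,q\delta)$.

\subsection{Generic Points}

Let $\cH$ be the completion of $K(Y)$ for the supremum norm of $U$. Let $\cH'$ be the completion of its maximal unramified extension. Both fields are discretely valued. The operators $\partial^{[m]}=\frac1{m!}(d/dt)^m$ extend to $\cH'$ with norm at most $1$.

A point $y\in U(C)$ is \defi{generic} if its reduction is not algebraic over $\F_q$. Such a point gives an isometric embedding $\cH\to C$. In both cases (A) and (B), the limit of any sequence of conjugates of the $x_n$ is generic.

Let $\iota\colon\cH'\to C$ be an isometric $K$-embedding. For $z\in C$ with $|z|<1$, the Taylor series
\begin{equation}\label{e:taylor}
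\iota^z(f)=\sum_{m\geq0}\iota(\partial^{[m]}f)z^m
\end{equation}
defines another one. By Hensel's lemma, $\iota^z$ is the only such embedding that has the same reduction as $\iota$ and sends $t$ to $\iota(t)+z$.

\subsection{The Unit Root Part}

Let $\cR\subset\cH'$ be the $\pi$-adic completion of the union of the finite \'etale extensions of $\cO(U')^\circ$ inside $\cH'$.

\begin{lem}\label{l:unit}
Each $\upsilon\in E_0$ equals $du$ for some $u\in\cR[1/p]$. Let $y,z\in U'(\C_p)$ lie in one residue disc, and let $\hat y,\hat z\colon\cR\to\cO_{\C_p}$ be lifts of them with the same reduction. Then $\int_y^z\upsilon=\hat z(u)-\hat y(u)$.
\end{lem}

\begin{proof}
We may take $\upsilon=\eta_i$. The map $\phi^*$ extends to $\cR$. Since $\alpha_i$ is a unit, the equations $T^q-\bar\alpha_iT=c$ are \'etale. So we can solve $\phi^*u-\alpha_iu=g_i$ in $\cR$ by successive approximation. The form $\theta=du-\eta_i$ satisfies $\phi^*\theta=\alpha_i\theta$. But $\phi^*$ multiplies the norm of a form by at most $|q|$, so $\theta=0$. The last assertion is Taylor's formula.
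\end{proof}

By \eqref{e:decomp}, there is therefore a constant $B\geq1$ such that
\begin{equation}\label{e:bounded}
\Big|\int_y^z(\bw_n-\be_n)\Big|\leq B
\end{equation}
for all $n$ and all $\C_p$-points $y,z$ of one class.

\subsection{The Positive Slope Part}

In the next two lemmas, $L$ is any complete algebraically closed extension of $K$.

\begin{lem}\label{l:descent}
Let $\eta\in E_+\otimes L$ have residue zero on $D_a\cap W$. Let $y,z$ be $L$-points of one class whose first $j$ images under $\phi$ lie in $W$. Then
\[\Big|\int_y^z\eta-\int_{\phi^jy}^{\phi^jz}\Phi^{-j}\eta\Big|\leq\|\Phi^{-j}\eta\|.\]
\end{lem}

\begin{proof}
The form $\Phi^{-1}\eta$ again has residue zero. We have $\phi^*\Phi^{-1}\eta=\eta+dg$ with $|g|\leq\|\Phi^{-1}\eta\|$. This gives the case $j=1$. Now iterate, using that $\|\Phi^{-j}\eta\|$ increases with $j$.
\end{proof}

\begin{lem}\label{l:growth}
There are rational numbers $0<2\delta_0<\delta<\min(r,1)$, a constant $B'$, and a finite set $S'$ of closed points of $\overline Y$ with the following property. Let $y$ be an $L$-point of $U$ not reducing into $S'$, or an $L$-point of $D_a$ with $v(t(y))\leq\delta_0$. Then every nonzero $\eta\in E_+\otimes L$ satisfies
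\[B\|\eta\|<\sup_{z\in D(y,\delta)}\Big|\int_y^z\eta\Big|\leq B'\|\eta\|.\]
\end{lem}

\begin{proof}
For $\eta\in E_+$ and $m\geq 1$, put $T_m\eta=\frac1m\partial^{[m-1]}(\eta/dt)$. These are the Taylor coefficients of a primitive of $\eta$. Extend $T_m$ linearly to a map $E_+\otimes\cH\to\cH$. We first show that the $\cH$-subspace
\[M=\{u\in E_+\otimes\cH\mid \sup\nolimits_m|T_mu|<\infty\}\]
is zero. Let $\partial=d/dt$ act on the coefficients of $u$. Then $T_m(\partial u)=\partial T_mu-(m+1)T_{m+1}u$, so $M$ is stable under $\partial$. Hence $M=M_0\otimes\cH$ for a subspace $M_0\subset E_+$.

Fix a residue disc of $U$ defined over $K$, with coordinate $z$. It gives an isometric inclusion of $R=\cO(U)^\circ$ in $\cO_K[[z]]$. The space $M_0$ consists of the forms whose primitive on this disc is bounded. So $M_0$ is stable under $\Phi$.

Suppose $M_0\neq0$. It contains an eigenvector $\eta$, with eigenvalue $|\alpha|<1$. Its bounded primitive $\ell$ satisfies $\phi^*\ell=\alpha\ell+g$, with $g$ overconvergent on $U$. The $q$-power map is injective on $\F_q[[z]]/(R/\pi)$, because an element of $R/\pi$ with zero differential is a $p$th power. Thus $\phi^*$ is an isometry of $(\cO_K[[z]]/R)[1/p]$. It follows that $\ell\in R[1/p]$.

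The triple $(\eta,g,\alpha)$ defines an extension of rank one overconvergent $F$-isocrystals, and $\ell$ splits it in the convergent category. On a smooth variety, the forgetful functor from overconvergent to convergent $F$-isocrystals is fully faithful \cite[Theorem 1.1]{Ked}. So $\ell$ is overconvergent and $\eta$ is exact, a contradiction. Therefore $M=0$.

Let $\Lambda$ be the unit ball of $E_+\otimes\cH$. The submodules
\[\Lambda_k=\{u\in\Lambda\mid |T_mu|\leq2B\text{ for }m\leq k\}\]
decrease and have zero intersection. Since $\cO_\cH$ is a complete discrete valuation ring, Chevalley's lemma gives $\Lambda_k\subset\pi\Lambda$ for some $k$. Hence the matrix $T$ of $(T_1,\dots,T_k)$ has a left inverse over $\cH$ with entries of norm less than $1/2B$.

Approximate this inverse by a matrix $Q$ of rational functions with $|Q|<1/2B$ and $|QT-1|<1$ in $\cH$. For suitable $S'$ and all small $\delta_0$, these finitely many inequalities hold at every point $y$ in the statement. At such a point,
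\[\max_{m\leq k}|(T_m\eta)(y)|>2B\|\eta\|\qquad(0\neq\eta\in E_+\otimes L).\]
The supremum in the lemma is $\max_m|(T_m\eta)(y)|p^{-m\delta}$. Choosing $\delta$ with $p^{-k\delta}>1/2$, and then $\delta_0<\delta/2$, gives the lower bound. The upper bound follows from Cauchy's estimate on $D(y,\delta/2)$.
\end{proof}

In case (A), choose a point $a_n\in U(K^\ur)$ in the class of $x_n$. In case (B), put $a_n=a$. Set
\[\epsilon_n=d(x_n,a_n).\]
We may assume that $\epsilon_n$ is bounded away from zero or tends to zero. The next two sections rule out these possibilities.

\section{Points Close to Unramified Points}

\begin{prop}\label{p:unramified}
The numbers $\epsilon_n$ are not bounded away from zero.
\end{prop}

\begin{proof}
Suppose they are. Then we are in case (A). Let $\sigma\in G_K$ lift the $q$-power Frobenius. The unramified points $\sigma^ja_n$ and $\phi^ja_n$ have the same reduction. Hence there is a rational $\epsilon>0$ with $d(\sigma^jx_n,\phi^jx_n)\geq\epsilon$ for all $n$ and $j\geq0$.

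Let $\sum_{j=0}^bc_jT^j$ be the characteristic polynomial of $\Phi$, so that $c_0\neq0$ and $c_b=1$. Let $\mathbf f_n$ be the Coleman primitive of $\bw_n$ that vanishes at a fixed point of $U(K)$. The function $\sum c_j\,\mathbf f_n\circ\phi^j$ is analytic on $U$. Therefore
\[\Psi_n(z_0,\dots,z_b)=\sum_jc_j\mathbf f_n(z_j)=\sum_jc_j\mathbf f_n(\phi^jz_0)+\sum_jc_j\int_{\phi^jz_0}^{z_j}\bw_n\]
is a pair of analytic functions on the $K$-affinoid defined by $d(z_j,\phi^jz_0)\geq\epsilon$. By \eqref{e:decomp}, it converges uniformly to the analogous pair $\Psi$ for $\bw$.

By \eqref{e:vanish}, $\mathbf f_n$ takes a single value on the conjugates of $x_n$, and this value lies in $K^2$. Put $z_j=\lim\sigma^jx_n$. The $2b$ functions
\[\Psi(z_l,\dots,z_{l+b}),\qquad 0\leq l<b,\]
then take values in $K$ at $(z_0,\dots,z_{2b-1})$. By Lemma~\ref{l:jacobian}, their Jacobian determinant vanishes there.

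Divide column $j$ of the Jacobian matrix by $(\omega^1/dt)(z_j)$. The rows become $(c_{j-l})_j$ and $(c_{j-l}\rho(z_j))_j$ for $0\leq l<b$, where $c_i=0$ for $i\notin[0,b]$. The determinant is a polynomial over $K$ of degree at most one in each $\rho(z_j)$. It is a nonzero polynomial, since the coefficient of $\rho(z_0)\cdots\rho(z_{b-1})$ is $\pm c_0^b$.

Scale this polynomial to be primitive, and reduce it. The reduction of $\rho(z_j)$ is $w^{q^j}$, where $w$ is transcendental over $\F_q$. Distinct squarefree monomials give distinct powers of $w$. So the determinant is nonzero, a contradiction.
\end{proof}

\section{Highly Ramified Points}

We now assume $\epsilon_n\to0$. In this section, conjugates are taken over $K^\ur$. The point $x_n$ has at least $v(\pi)/\epsilon_n$ conjugates, and each conjugate $y$ satisfies $d(y,a_n)=\epsilon_n$.

For large $n$, distinct conjugates satisfy
\begin{equation}\label{e:separated}
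d(y,y')<2.
\end{equation}
Indeed, $\omega_n^1$ has no zero on $D(y,1/2)$, because $\lim x_n$ is generic. So its primitive is injective on $D(y,2)$, and we apply \eqref{e:vanish}.

Let $l_n$ be the largest integer with $q^{l_n}\epsilon_n\leq\delta_0$. Let $k_n$ be the least integer $k\geq0$ with $\|\Phi^{-k}\be_n\|\geq1$, or $\infty$ if $\be_n=0$. We have $l_n\to\infty$. For large $n$, Lemma~\ref{l:growth} applies at $\phi^jy$ for every conjugate $y$ and every $j\leq l_n$.

\subsection{Clusters of Conjugates}

\begin{lem}\label{l:cluster}
There is a constant $c>0$ such that, for large $n$ and $k_n\leq j\leq l_n$, the disc $D(x_n,\delta q^{-j})$ contains at least $cq^j$ conjugates of $x_n$.
\end{lem}

\begin{proof}
Let $\eta$ be a component of $\Phi^{-j}\be_n$ with $\|\eta\|\geq1$. Put $s=\phi^jx_n$ and $\epsilon=q^j\epsilon_n$. The function $F(z)=\int_s^z\eta$ is analytic on the class of $s$.

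Let $y$ be a conjugate of $x_n$. By \eqref{e:vanish}, \eqref{e:bounded}, and Lemma~\ref{l:descent}, we have $|F(\phi^jy)|\leq B\|\eta\|$. By Lemma~\ref{l:growth}, $F$ is not dominated by its constant term on $D(\phi^jy,\delta)$, so it has a zero there. This zero lies on the circle $d(z,\phi^ja_n)=\epsilon$.

We count the zeros of $F$ on this circle. Put $i=l_n-j$ and $A=\|\Phi^{-i}\eta\|$. The map $\phi^i$ sends the annulus $\epsilon/2\leq d(z,\phi^ja_n)\leq3\epsilon/2$ into the annulus
\[\delta_0/2q\leq d(z,\phi^{l_n}a_n)\leq3\delta_0/2.\]
On the latter annulus, the integrals of $\Phi^{-i}\eta$ are at most $B''A$, where $B''>1$ is independent of $n$ and $j$. By Lemma~\ref{l:descent}, $|F|\leq B''A$ on the former annulus.

On the other hand, $D(s,\delta q^{-i})$ lies in our circle and maps onto $D(\phi^is,\delta)$. By Lemmas~\ref{l:descent} and~\ref{l:growth}, the maximum of $|F|$ on the circle exceeds $A$. The Newton polygon now shows that $F$ has at most $4(\log_pB'')/\epsilon$ zeros on the circle.

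There are at least $q^jv(\pi)/\epsilon$ conjugates. So at least $cq^j$ of them share a zero, where $c=v(\pi)/(4\log_pB'')$. By \eqref{e:distance}, any two of these satisfy $d(y,y')\geq\delta q^{-j}$. Finally, apply an element of inertia that carries one of them to $x_n$.
\end{proof}

\subsection{Early Growth}

\begin{prop}\label{p:early}
The sequence $k_n$ has no bounded subsequence.
\end{prop}

\begin{proof}
Suppose $k_n$ is bounded, and fix $j\geq\sup k_n$. Put $x=\lim x_n$. By Lemma~\ref{l:cluster} and \eqref{e:separated}, there are at least $cq^j$ distinct points $y\in D(x,\delta q^{-j})$ with $\int_x^y\bw=0$.

The pair $(z,z')\mapsto\int_z^{z'}\bw$ is analytic on the $K$-affinoid $d(z,z')\geq\delta q^{-j}$ in $U\times U$. Lemma~\ref{l:jacobian} therefore gives $\rho(y)=\rho(x)$ for each of these points.

Since $\rho$ has norm one and nonconstant reduction, $|\partial^{[m]}\rho|=1$ for some $m\geq1$. So the equation $\rho(y)=\rho(x)$ has at most $m$ solutions in the class of $x$. This is a contradiction for large $j$.
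\end{proof}

\subsection{Late Growth}

The following example shows why the remaining case needs a different argument.

\begin{eg}
For $k\geq1$, the series $t+p^k\log(1+t)$ has $p^{k+1}-1$ zeros of valuation $1/(p^{k+1}-1)$. They are conjugate, and their differences have this same valuation. As $k\to\infty$, no two of them remain in a common residue disc of the limit.
\end{eg}

\begin{prop}\label{p:late}
The sequence $k_n$ does not tend to infinity.
\end{prop}

\begin{proof}
Suppose it does. Put $m_n=\min(k_n,l_n)$, which tends to infinity. The sequence $\Phi^{-m_n}\be_n$ is bounded; let $\bz=(\zeta^1,\zeta^2)\in E_+^2$ be its limit. In particular, $\be_n\to0$. By Lemma~\ref{l:unit}, $\bw=d\mathbf u$ for a pair $\mathbf u=(u^1,u^2)$ of elements of $\cO(W)+\cR[1/p]\subset\cH'$.

\smallskip
\emph{Step 1: the limiting equation.} Let $\Sigma_n$ be the set of conjugates $y$ with $d(x_n,y)\geq\delta_0q^{-m_n-1}$. If $m_n=l_n$, it contains all the conjugates. Otherwise, Lemma~\ref{l:cluster} applies with $j=m_n$. In either case, $\#\Sigma_n\to\infty$.

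Choose $y_n\in\Sigma_n$. Put $x=\lim x_n$ and $y=\lim y_n$, and for $m\geq0$ put
\[x^{(m)}=\lim\phi^{m_n-m}x_n,\qquad y^{(m)}=\lim\phi^{m_n-m}y_n,\qquad s_m=t(y^{(m)}).\]
Then $s_{m+1}^q=s_m$. By \eqref{e:distance}, the points $x^{(m)}$ and $y^{(m)}$ lie in one class. On this class, write $\int_{x^{(m)}}^z\Phi^m\bz=G_m(t(z))$. If the class is a disc, $G_m$ is a pair of Taylor series at $t(x^{(m)})$. If it is the annulus, $G_m$ is a pair of Laurent series.

Fix lifts $\hat x_n$ of the $x_n$ to $\cR$, and lift each $y_n$ with the same reduction. Since $x$ and $y$ are generic, the limits of these lifts extend to isometric embeddings $\iota_x,\iota_y\colon\cH'\to C$. Lemma~\ref{l:unit} gives
\[\lim\int_{x_n}^{y_n}(\bw_n-\be_n)=\iota_y(\mathbf u)-\iota_x(\mathbf u).\]
By Lemma~\ref{l:descent} with $j=m_n-m$, the limit of $\int_{x_n}^{y_n}\be_n$ differs from $G_m(s_m)$ by at most $\|\Phi^m\bz\|$. So \eqref{e:vanish} becomes
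\begin{equation}\label{e:limit}
\iota_y(\mathbf u)=\iota_x(\mathbf u)-\lim_{m\to\infty}G_m(s_m).
\end{equation}

Let $F_0\subset C$ be the smallest complete algebraically closed extension of $K$ over which $\iota_x(\mathbf u)$ and all the $x^{(m)}$ are defined. It contains the coefficients of all the $G_m$, and it has a countable dense subset. Since $\#\Sigma_n\to\infty$, there are uncountably many possible limits $y$, and they are uniformly separated by \eqref{e:separated}. We may therefore choose $(y_n)$ so that $t(y)\notin F_0$.

\smallskip
\emph{Step 2: the point $y$ depends on the $s_m$.} Let $F_1$ be the closure of $F_0(s_0,s_1,\dots)$. Let $F_2$ be its completed algebraic closure in $C$. By \eqref{e:limit}, $\iota_y(u^1)\in F_1$.

We claim that $t(y)$ lies in the completed algebraic closure of $K(\iota_y(u^1))$. Approximate $u^1$ by an element $u'\in\cH'$ that is algebraic over $K(t)$. Since $|\partial u^1|=1$, we can use \eqref{e:taylor} to solve $\iota_y^z(u')=\iota_y(u^1)$, with $z\to0$ as $u'\to u^1$. As $u'$ is nonconstant, $t$ is algebraic over $K(u')$. So $t(y)+z$ is algebraic over $K(\iota_y(u^1))$, and the claim follows.

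Consequently $\iota_y(\cH')\subset F_2$. Moreover, $\iota_y(u^1)\notin F_0$ by our choice of $y$. By \eqref{e:limit}, this forces $\bz\neq0$ and $s_0\notin F_0$.

\smallskip
\emph{Step 3: moving the solution.} Put $e_m=\sup_{b\in F_0}v(s_m-b)$. These numbers are finite and nonnegative. Taking $q$th powers gives
\[e_m\geq\min(2e_{m+1},e_{m+1}+1),\qquad e_m\geq\min(qe_{m+1},1).\]
The first inequality shows that $e_m\to0$.

Fix $m$ with $e_m<\delta$, and take any $y'\in D(y^{(m)},\delta)$. Put $s_m'=t(y')$. Choose successive $q$th roots $s_i'$, for $i>m$, with $v(s_i'-s_i)\geq\delta q^{m-i}$. By the second inequality, $v(s_i'-s_i)>e_i$ for all $i\geq m$.

Factoring into linear terms, we find $|f(s_i')-f(s_i)|<|f(s_i)|$ for every nonzero rational function $f$ over $F_0$. So $s_i\mapsto s_i'$ defines an isometric $F_0$-embedding $\tau\colon F_1\to C$ that induces the inclusion on residue fields. Extend $\tau$ to $F_2$. The absolute Galois group of $F_1$ surjects onto that of its residue field, so we can arrange that the extension also induces the inclusion on residue fields.

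Now $\tau\circ\iota_y$ and $\iota_y$ have the same reduction. Hence $\tau\circ\iota_y=\iota_y^z$ for some $z$ with $|z|<1$. Apply $\tau$ to \eqref{e:limit} and subtract. We find that
\[P:=\lim_{i\to\infty}\big(G_i(s_i')-G_i(s_i)\big)\]
is a value of the pair of power series
\[H(z)=\iota_y(\mathbf u)-\iota_y^z(\mathbf u),\qquad |z|<1.\]
The pair $H$ does not depend on $m$ or on $y'$. By Lemma~\ref{l:descent}, for every linear form $\lambda$ on $C^2$,
\begin{equation}\label{e:P}
\Big|\lambda(P)-\int_{y^{(m)}}^{y'}\Phi^m\lambda(\bz)\Big|\leq\|\Phi^m\lambda(\bz)\|.
\end{equation}

\smallskip
\emph{Step 4: tangent directions.} The coefficients of $H$ are bounded, and their absolute values lie in $|K|$. By Weierstrass preparation, the first coordinate of $H$ is a polynomial times a unit on the open unit disc. Let $z_1,\dots,z_h$ be its zeros in that disc. They are simple, because $\iota_y^{z_i}(\partial u^1)\neq0$. Define linear forms
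\[\lambda_i(P^1,P^2)=P^2-\iota_y^{z_i}(\rho)P^1.\]
Then $\lambda_i$ kills $H'(z_i)$. If $P=H(z)$ is sufficiently small, then $z$ is close to some $z_i$ with $H(z_i)=0$. Hence
\begin{equation}\label{e:tangent}
\min_i|\lambda_i(P)|=O(|P|^2)
\end{equation}
as $P$ tends to zero in the image of $H$.

Since $\rho$ is nonconstant, $\iota_y^{z_i}(\rho)\notin K$. But $\bz$ has coefficients in $K$. So $\lambda_i(\bz)$ has a nonzero coefficient on every eigenvector that occurs in $\zeta^1$ or $\zeta^2$. Thus there is $c'>0$ with
\[\|\Phi^m\lambda_i(\bz)\|\geq c'\|\Phi^m\bz\|\qquad\text{for all $i$ and $m$.}\]

For each large $m$, choose $y'\in D(y^{(m)},\delta)$ at which the $h$ analytic functions $\int_{y^{(m)}}^{y'}\Phi^m\lambda_i(\bz)$ all attain their maximal absolute values. The point $y^{(m)}$ is generic, or it lies in $D_a$ with $v(s_m)\leq\delta_0$. So Lemma~\ref{l:growth} and \eqref{e:P} give
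\[|P|\leq B'\|\Phi^m\bz\|,\qquad |\lambda_i(P)|\geq c'\|\Phi^m\bz\|\quad\text{for all }i.\]
The numbers $\|\Phi^m\bz\|$ are nonzero and tend to zero. This contradicts \eqref{e:tangent}.
\end{proof}

Propositions~\ref{p:unramified}, \ref{p:early}, and~\ref{p:late} exclude every case. This proves Theorem~\ref{t:degree}.

\section{Bounds for Packets}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Let $x$ lie in a $G_K$-stable $V$-packet, and let $\omega\in V$ be nonzero. Choose an algebraic point $x'$ close to $x$. The number $\int_{x'}^x\omega$ is fixed by $G_{K(x')}$, so it lies in $K(x')$ by the Ax--Sen--Tate theorem. Thus $x$ is a zero of a nonzero convergent power series over $K(x')$, and $x$ is algebraic.

By Theorem~\ref{t:degree}, the packet lies in $X(K')$ for a finite extension $K'$ depending only on $g$ and $K$. Enlarge $K'$ so that every genus $g$ curve over $K$ has an adapted model over $K'$.

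We finish as in \cite{Sto,KRZB}. The set $X(K')$ lies in a bounded number of discs and annuli, at depth bounded away from zero. On each of them, admissibility provides a nonzero $\omega\in V$ with zero residue and with $c(\omega)=0$. The abelian integral of $\omega$ is then an analytic primitive of $\omega$, and Lemma~\ref{l:zeros} applies.
\end{proof}

\begin{cor}\label{c:global}
Fix $g\geq3$, $d\geq1$, and $p$. Let $X$ be a curve of genus $g$ with a rational point over a number field $F$ of degree at most $d$, and suppose $\operatorname{rank}J(F)\leq g-3$. At every place above $p$, the Chabauty--Coleman locus in $X(\C_p)$ has size bounded in terms of $g$, $d$, and $p$.
\end{cor}

\begin{proof}
There are finitely many possible completions $K$. The annihilator of $J(F)$ in $H^0(X_K,\Omega^1)$ has dimension at least $3$. The locus is the packet of the rational point for this annihilator.
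\end{proof}

\begin{rem}
Taking $V=H^0(X,\Omega^1)$ and $g\geq3$, Theorem~\ref{t:count} bounds Galois-stable torsion packets without the condition on the reduction in \cite{KRZB}. Corollary~\ref{c:global} likewise bounds the points of $X$ in the divisible hull of $J(F)$. These two consequences are already known from \cite{DGH,Kuh}. The proof here is local and uses no heights.
\end{rem}

\begin{rem}
One integral is not enough, even for good reduction. Suppose $X$ covers an elliptic curve $E$ over $K$, and let $V$ be spanned by the pullback of the invariant differential. The preimage of the torsion subgroup of $E$ is an infinite $G_K$-stable $V$-packet, and its points have unbounded degree.
\end{rem}

\end{document}
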